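# Smooth parametrized surgery and the LA-theory of S[ΩM]

Claude

*Autonomous unpublished manuscript*

## Introduction

One would like to know the homotopy type of the diffeomorphism group of a compact manifold $M$. The space $G(M)$ of homotopy automorphisms belongs to homotopy theory, so the problem is to describe the *structure space* $\mathcal S(M)$. This is the moduli space of smooth manifolds with a homotopy equivalence to $M$ relative to the boundary. It contains $G(M)/\mathrm{Diff}(M)$ as a union of components.

Surgery theory describes only the block version of $\mathcal S(M)$. The difference is governed by concordance theory with its involution, see [Ha] and [WW1]. Hsiang and Sharpe [HS] combined the two theories in low degrees, and [BL] and [BF] do so away from 2 or rationally. At the prime 2 the theories interact. Weiss and Williams encoded the interaction in a map $\Xi$ from $L$-theory to the Tate construction on $K$-theory [WW2], and used it to define $LA$-theory. They proved in [WW4] that $LA$-theory describes structure spaces of closed *topological* manifolds in the concordance stable range. Kro [Kr] constructed ring spectrum models of $S[\Omega M]$ with twisted involution, intended as input for this theory.

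A smooth counterpart is anticipated in the survey [WW3], but to our knowledge no proof has appeared. The smooth theorem of [DWW] concerns manifolds stabilized by products with discs, where duality is lost.

This paper proves the smooth case, in the form of a surgery exact sequence. Let $M$ have dimension $d\ge5$. Let $\mathcal N(M)$ be the space of reductions of its Spivak fibration to a vector bundle of rank exactly $d$. This is a space of sections with fibre $G/O(d)$. Let $LA(M)$ be the quadratic $LA$-theory space of $S[\Omega M]$, with duality twisted by the Spivak fibration. We construct a sequence
$$\mathcal S(M)\longrightarrow \mathcal N(M)\xrightarrow{\ \sigma\ } LA(M)$$
and show that it is a fibre sequence in the concordance stable range. The fundamental group is arbitrary, $d$ may have either parity, and no prime is inverted. The main result is Theorem 3.9, which also covers Poincaré complexes that are not known to be manifolds. It gives a complete obstruction to making a fibration over a base of dimension up to about $d/3$ into a smooth bundle of closed manifolds. It also identifies the metastable homotopy groups of $G/\mathrm{Top}(d)$ with the $LA$-groups of the sphere spectrum.

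The proof uses neither controlled algebra nor the topological theorem. The idea of mapping cobordism categories to $K$-theory is due to Bökstedt and Madsen [BM], and Raptis and Steimle [RS] used it to prove index theorems. Its hermitian refinement, and the analogy between Genauer's sequence and the Bott sequence, come from [C2]. Our induction on the dimension follows Hatcher's. We add a quadratic kernel defined on whole cobordism categories, and an argument that identifies the resulting map on $h$-cobordisms without comparing it to any other index map.

Section 1 sets up the algebra. Section 2 constructs the quadratic kernel. Section 3 defines $\sigma$ and proves the main theorem, and Section 4 draws consequences. The appendix states the results we take from the literature.

Limits and colimits are homotopy limits and colimits. A map is $k$-connected if its fibres are $(k-1)$-connected.

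## 1. Modules over S[ΩX] and their duality

Apart from the packaging in Lemma 1.2, the material of this section is from [C1] and [C2]. We write it covariantly, so that spaces enter through their chains.

### Basic definitions

Let $X$ be a connected finite complex. Let $\nu$ be a stable spherical fibration of rank $-d$ on $X$, viewed as a local system of invertible spectra, and put $\nu'=\Sigma^{-1}\nu$.

Let $\mathcal C$ be the smallest stable subcategory of $\mathrm{Fun}(X,\mathrm{Sp})$ containing the objects $x_!S$ for $x\in X$. It is the category of finite $S[\Omega X]$-modules. Its $K$-theory is Waldhausen's $A(X)$, with $\pi_0=\mathbb Z$. A finite space $Y$ over $X$ gives an object $\langle Y\rangle$ of $\mathcal C$ with fibres $\Sigma^\infty_+Y_x$. Put $T=\langle X\rangle$.

**Definition 1.1.** For $P,P'\in\mathcal C$ let
$$\Lambda(P)=\operatorname*{colim}_X(P\wedge\nu),\qquad B(P,P')=\operatorname*{colim}_X(P\wedge P'\wedge\nu),\qquad Q(P)=B(P,P)_{hC_2}.$$

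Thus $\Lambda(P)=B(P,T)$, and $\Lambda\langle Y\rangle$ is the Thom spectrum $Y^\nu$. There is a duality $D$ on $\mathcal C$ with $B(P,P')\simeq\mathrm{map}(DP,P')$. On free modules it reverses loops and twists by the monodromy of $\nu$. We need no strict model of this involution.

The pair $(\mathcal C^{op},Q)$ is a Poincaré $\infty$-category [C1, §4.4]. A *Poincaré object* is an object $P$ with a point of $\Omega^\infty Q(P)$ whose symmetrization $DP\to P$ is an equivalence.

### The diagonal

For an object $P$ over $T$, write $\widetilde P$ for the fibre of the structure map $\varepsilon\colon P\to T$.

**Lemma 1.2.** *There is a functor $E\colon\mathcal C_{/T}\to\mathrm{Sp}$ with a natural fibre sequence*
$$Q(\widetilde P)\to E(P)\to\Lambda(\widetilde P).$$
*For $P=\langle Y\rangle$ the second map has a section $\bar\delta$, natural in $Y$.*

**Proof.** Regard $P_x\wedge P_x$ as a genuine $C_2$-spectrum. Its geometric fixed points are $P_x$. Put
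$$Q^v(P)=\operatorname*{colim}_{x\in X}\,(P_x\wedge P_x)^{C_2}\wedge\nu_x .$$
Isotropy separation gives a fibre sequence $Q\to Q^v\xrightarrow{\lambda}\Lambda$. Forgetting equivariance gives $b\colon Q^v(P)\to B(P,P)$. The diagonals of the spaces $Y_x$ give a natural map $\delta\colon\Lambda\langle Y\rangle\to Q^v\langle Y\rangle$.

On $\mathcal C_{/T}$ there are two natural maps $Q^v(P)\to\Lambda(P)$, namely $\lambda$ and $(1\wedge\varepsilon)b$. Both are natural retractions of $\delta$. Let $\bar Q(P)$ be the fibre of $Q^v(P)\to Q^v(T)$. The two maps induce
$$\bar\lambda,\ u\colon\bar Q(P)\to\Lambda(\widetilde P),$$
and we define $E(P)$ as their equalizer. The map $\delta$ induces $\bar\delta$.

Since $Q^v$ is quadratic with cross effect $B$, the fibre of $u$ is $Q^v(\widetilde P)$, see [C1, §1.1]. On this fibre $\bar\lambda$ restricts to $\lambda$. Hence the fibre of $E(P)\to\Lambda(\widetilde P)$, which is the fibre of $(u,\bar\lambda)$, is $Q(\widetilde P)$. ∎

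### Algebraic cobordism categories

Let $I_n$ be the poset of intervals $[i,j]\subseteq[n]$, ordered by inclusion. Call a diagram $P$ on $I_n$ *admissible* if $P[i,l]$ is the pushout of $P[i,k]\leftarrow P[j,k]\to P[j,l]$ whenever $i\le j\le k\le l$. For a spectrum valued functor $F$, an admissible diagram $P$ and an arrow $P_\partial\to P$, put
$$F_n(P)=\lim_{I_n}\Sigma F(P),\qquad F^\partial(P_\partial\to P)=\mathrm{fib}\big(F(P_\partial)\to F(P)\big).$$
Combining the two gives $F^\partial_n$ on admissible diagrams of arrows.

Admissible diagrams with $Q_n$ form a Poincaré $\infty$-category, and so do admissible diagrams of arrows with $Q^\partial_n$. Let $\mathrm{Cob}_n(\nu)$ and $\mathrm{Cob}^\partial_n(\nu)$ be their spaces of Poincaré objects. These are the nerves of the cobordism categories of [C2], for $(\mathcal C^{op},Q)$ and for its metabolic category.

**Definition 1.3.** Let $LA(X,\nu)=\Omega|\mathrm{Cob}_\bullet(\nu)|$, and write $LA_j$ for its homotopy groups.

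This is the quadratic Grothendieck–Witt space. Theorem A.1 justifies the name.

Put $U=\Sigma^{-1}DT$. Then $\Lambda_n$ is corepresented by the constant diagram on $U$, and $\Lambda_n^\partial$ by the constant diagram on the arrow $U\to0$. They are the duals of the constant diagrams on $T$ and on $\mathrm{id}_T$.

## 2. Quadratic kernels

A degree one normal map has a quadratic kernel. The pieces of a manifold in a cobordism category do not have degree one, so we define kernels for maps of degree zero instead. The construction is a coherent form of the boundary of an algebraic normal pair, due to Ranicki and Weiss, see [We].

### The construction

**Definition 2.1.** Let $\mathrm{Poin}_n(\nu)$ be the space of pairs $(Y,c)$ of the following kind. The first entry is an admissible diagram of finite spaces over $X$. With $P=\langle Y\rangle$, the second is a point $c\in\Omega^\infty\Lambda_n(\widetilde P)$ whose image under
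$$\Lambda_n(\widetilde P)\to\Lambda_n(P)\xrightarrow{b\delta}B_n(P,P)$$
is nondegenerate. Define $\mathrm{Poin}^\partial_n(\nu)$ in the same way, using diagrams of maps $Y_\partial\to Y$ and $\Lambda^\partial_n$.

So $c$ is a fundamental class together with a nullhomotopy of its image in $\Lambda_n(T)$. In the case with boundary the nullhomotopy is no extra datum, because $\Lambda^\partial(\mathrm{id}_T)=0$. Restriction to the boundary is a map $\mathrm{Poin}^\partial_\bullet(\nu)\to\mathrm{Poin}_\bullet(\nu)$. Its fibre over the vertex $\emptyset=(\emptyset,0)$ is $\mathrm{Poin}_\bullet(\nu')$.

**Construction 2.2.** Let $P$ be an admissible diagram over $T$, and let $e\in\Omega^\infty E_n(P)$. The image of $e$ in $\Lambda_n(\widetilde P)$ is a map $c\colon U\to\widetilde P$. Let $K=\widetilde P/U$. Then $P/U$ lies over $T$ with fibre $K$.

The image of $e$ in $E_n(P/U)$ lies over the composite $U\to\widetilde P\to K$, which has a tautological nullhomotopy. By Lemma 1.2 we obtain a point $q\in\Omega^\infty Q_n(K)$. We call $(K,q)$ the *kernel* of $(P,e)$. It is natural for maps over $T$. Adding to $e$ a point of $\Omega^\infty Q_n(\widetilde P)$ adds the image of that point to $q$.

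For $(Y,c)\in\mathrm{Poin}_n(\nu)$, let $\kappa(Y,c)$ be the kernel of $(\langle Y\rangle,\bar\delta c)$. By the definition of $u$, the map $U\to P$ is dual to $P\to T$. So the bilinear form on $K$ is obtained from that on $P$ by algebraic surgery, and it is nondegenerate [C2, §1.1].

All steps are universal constructions, and the simplicial operators preserve the constant diagram $U$. The same applies to arrows, with $U\to0$ in place of $U$. We get simplicial maps
$$\kappa\colon\mathrm{Poin}_\bullet(\nu)\to\mathrm{Cob}_\bullet(\nu),\qquad \kappa^\partial\colon\mathrm{Poin}^\partial_\bullet(\nu)\to\mathrm{Cob}^\partial_\bullet(\nu).$$

The object $Z=\kappa(\emptyset)$ is not zero: its underlying object is $\Omega T\oplus\Sigma U$. It has the nullcobordism $\kappa^\partial(\emptyset)$, whose underlying arrow is the projection $Z\to\Omega T$. Gluing with this nullcobordism identifies the fibre of $|\mathrm{Cob}^\partial(\nu)|\to|\mathrm{Cob}(\nu)|$ over $Z$ with $|\mathrm{Cob}(\nu')|$, by Theorem A.1(ii).

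**Lemma 2.3.** *With this identification, $\kappa^\partial$ covers $\kappa$ and induces $\kappa$ on fibres:*
$$\begin{array}{ccccc}
|\mathrm{Poin}(\nu')|&\to&|\mathrm{Poin}^\partial(\nu)|&\to&|\mathrm{Poin}(\nu)|\\
\downarrow&&\downarrow&&\downarrow\\
|\mathrm{Cob}(\nu')|&\to&|\mathrm{Cob}^\partial(\nu)|&\to&|\mathrm{Cob}(\nu)|.
\end{array}$$

**Proof.** The right square commutes because the boundary of $U\to0$ is $U$.

Let $(Y,c)\in\mathrm{Poin}_n(\nu')$ and $P=\langle Y\rangle$. Now $c$ is a map $\Sigma U\to\widetilde P$, and $\kappa(Y,c)=(K,q)$ with $K=\widetilde P/\Sigma U$. The arrow underlying $\kappa^\partial(Y,c)$ is $\Omega T\oplus\Sigma U\to\widetilde P$, given by the connecting map and, up to sign, by $c$. Its pushout with $Z\to\Omega T$ is $K$. The form on this union is the difference of two nullhomotopies of the form of $Z$ in $Q_n(K)$, one from $\kappa^\partial(Y,c)$ and one from $\kappa^\partial(\emptyset)$. We must show that the difference is $q$.

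The point $e=\bar\delta c$ lies in $\Omega E_n(P)$, which is the fibre of the boundary map $E^\partial_n(0\to P)\to E_n(0)$. Push it along $P\to P/\Sigma U$. By the definition of $q$, it becomes the image of $q\in\Omega^\infty\Omega Q_n(K)$. So the pushforward of $\kappa^\partial(Y,c)$ to the arrow $Z\to K$ is the kernel of the zero point of $E_n^\partial(0\to P/\Sigma U)$, with $q$ added to its form. By naturality, the kernel of that zero point is the pushforward of $\kappa^\partial(\emptyset)$. The difference is therefore $q$. These identifications are natural in $(Y,c)$ and in $[n]$. ∎

### Comparison with the surgery obstruction

Let $(X,A)$ be a finite Poincaré pair of formal dimension $d$ with Spivak fibration $\nu$. The fundamental class of the pair makes $A$ a vertex of $\mathrm{Poin}(\nu)$, and $X$ an edge $[X]$ from $\emptyset$ to $A$. Since $\widetilde T=0$, the edges $Y$ from $\emptyset$ to $A$ for which $Y\to X$ is an equivalence form a contractible space.

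**Proposition 2.4.** *Let $f\colon N\to X$ be a degree one normal map that is the identity on $A$, viewed as an edge from $\emptyset$ to $A$. Then $\kappa(N)\simeq\kappa[X]\oplus K_f$ for a Poincaré object $K_f$ of $(\mathcal C^{op},Q)$. The class of $K_f$ in $L^h_d(\mathbb Z[\pi_1X],w)$ is Wall's surgery obstruction.*

**Proof.** Let $P$ and $P_X$ be the diagrams on $I_1$ given by $N$ and $[X]$, with fundamental classes $c$ and $c_X$. The map $f\colon P\to P_X$ preserves the nondegenerate bilinear forms. Hence its dual $f^!$ is a section. Let $r\colon P\to K_f$ be the cofibre of $f^!$. Then $(f,r)\colon P\to P_X\oplus K_f$ is an orthogonal splitting over $T$, and $K_f$ vanishes at both ends of the edge.

We have
$$\bar Q_1(P)\simeq\bar Q_1(P_X)\oplus B_1(P_X,K_f)\oplus Q^v_1(K_f).$$
By orthogonality, the middle component of $\bar\delta c$ is null. So the $K_f$-component of $u(\bar\delta c)=c$ is null, which amounts to the identity $c\simeq f^!c_X$. Thus the kernel splits as claimed. The form on $K_f$ is $r_*\delta(c)$, with its linear part trivialized by this identity. In other words, it is
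$$r_*\big(\delta(f^!c_X)-f^!_*\delta(c_X)\big).$$
The difference in brackets is the geometric Hopf invariant of the Umkehr map, evaluated on the fundamental class. By Theorem A.4(i), its linearization gives the surgery obstruction. ∎

## 3. Parametrized surgery

We first define $\sigma$. Then we relate dimensions $d$ and $d+1$ through the space of $h$-cobordisms. This reduces the main theorem to one statement about $h$-cobordisms and one about path components.

### The construction

Let $(X,A)$ be a connected finite Poincaré pair of formal dimension $d\ge5$, where $A$ is a closed smooth manifold, possibly empty. On $A$ we identify $\nu$ with $S^{-TA-\mathbb R}$.

**Definition 3.1.** Let $\mathcal N(X)$ be the space of pairs $v=(V,\alpha)$. Here $V$ is a vector bundle of rank $d$ on $X$ extending $TA\oplus\mathbb R$, and $\alpha\colon S^{-V}\simeq\nu$ extends the identification on $A$. Let $\mathcal S(X)$ be the moduli space of compact smooth manifolds $N$ with boundary $A$ and a homotopy equivalence $N\to X$ relative to $A$.

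**Construction 3.2.** Given $v$, consider the category of $d$-dimensional cobordisms $W$ with a bundle map $TW\to V$. An $n$-simplex of its nerve is a manifold $W\subset[a_0,a_n]\times\mathbb R^\infty$ cut at $a_0<\dots<a_n$. Let $Y[i,j]$ be the part over $[a_i,a_j]$.

For $t\in[a_i,a_j]$, the Pontryagin–Thom collapse restricted to $\{t\}\times\mathbb R^\infty$ gives, through $\alpha$, a point of $\Omega^\infty\Sigma\Lambda\langle Y[i,j]\rangle$. Map the nerve of $I_n$ to $[a_0,a_n]$ affinely on simplices, sending $[i,j]$ to $(a_i+a_j)/2$. The collapses then form a point of $\Omega^\infty\Lambda_n\langle Y\rangle$. It is nondegenerate by Atiyah duality.

Let $\mathrm{Man}_n(v)$ be the space of $n$-simplices together with a nullhomotopy of the image of this point in $\Lambda_n(T)$. We have a semi-simplicial map
$$\mathrm{Man}_\bullet(v)\to\mathrm{Poin}_\bullet(\nu).$$
As $I_n$ is contractible, the simplicial space $\Omega^\infty\Lambda_\bullet(T)$ is constant with value $\Omega^{\infty-1}X^{-V}$. So $|\mathrm{Man}(v)|$ is a fibre of the equivalence in Theorem A.2(i), and is contractible.

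Hence the paths from $\emptyset$ to $A$ in $|\mathrm{Man}(v)|$ form a contractible space. Applying $\kappa$ gives a path in $|\mathrm{Cob}(\nu)|$ from $\kappa(\emptyset)$ to $\kappa(A)$, and these endpoints do not depend on $v$. Let $LA(X)$ be the space of all paths between them, based at $\kappa[X]$. Translation identifies it with $LA(X,\nu)$. We have defined a map
$$\sigma\colon\mathcal N(X)\to LA(X).$$
Let $\mathcal F(X)$ be its fibre over the base point.

Consider the space of pairs consisting of $v$ and an edge $N$ of $\mathrm{Man}(v)$ from $\emptyset$ to $A$ such that $N\to X$ is an equivalence. This space is $\mathcal S(X)$. Indeed, $V$ is determined by $TN$. By Atiyah duality, the choices of $\alpha$ together with a homotopy between the fundamental classes form a contractible space.

The image of such an edge in $\mathrm{Poin}(\nu)$ is canonically $[X]$. So $\sigma$ is canonically null on $\mathcal S(X)$, and we get
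$$\Phi_X\colon\mathcal S(X)\to\mathcal F(X).$$
Everything is functorial for homotopy equivalences of $X$ relative to $A$.

### Raising the dimension

Let $M$ be a compact connected smooth $d$-manifold with boundary $A$. We identify $M$ with the part $M\times0\cup A\times I$ of the boundary of $M\times I$, and call $M\times1$ the free boundary. Let $H(M)$ be the moduli space of $h$-cobordisms on $M$.

**Construction 3.3.** Let $\mathcal N^h(M)$ be the space of rank $d+1$ reductions of $\nu'$ on $M\times I$, together with a further reduction to rank $d$ on $M\times1$, all standard on $M$.

A point $z\in\mathcal N^h(M)$ determines a category of $(d+1)$-dimensional cobordisms with free boundary. Let $\mathrm{Man}^\partial_\bullet(z)$ be its nerve. Its realization is contractible by Theorem A.2(ii), because $M\times1\to M\times I$ is an equivalence. Collapse maps in a half-space give $\mathrm{Man}^\partial_\bullet(z)\to\mathrm{Poin}^\partial_\bullet(\nu)$.

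Let $LA^h(M)$ be the space of paths from $\kappa^\partial(\emptyset)$ to $\kappa^\partial(M)$ in $|\mathrm{Cob}^\partial(\nu)|$, based at the edge given by $M\times I$. By Theorem A.1(iii), $LA^h(M)\simeq A(M)$. Proceeding as in Construction 3.2, we obtain
$$\sigma^h\colon\mathcal N^h(M)\to LA^h(M),\qquad \Phi^h_M\colon H(M)\to\mathcal F^h(M)=\mathrm{fib}(\sigma^h).$$

For a structure $f\colon N\to M$, let $X_f$ be the mapping cylinder. It is a Poincaré pair of dimension $d+1$ with boundary $M\cup_AN$.

**Lemma 3.4.** *Restriction to the free boundary gives a commutative square*
$$\begin{array}{ccc}
H(M)&\to&\mathcal S(M)\\
\downarrow&&\downarrow\\
\mathcal F^h(M)&\to&\mathcal F(M).
\end{array}$$
*Over $(N,f)\in\mathcal S(M)$, the maps $\sigma^h$ and $\Phi^h_M$ induce on fibres the maps $\sigma$ and $\Phi$ for $X_f$.*

**Proof.** Let $z\in\mathcal N^h(M)$ have boundary part $v$ and rank $d+1$ part $v'$. The sequence
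$$\mathrm{Man}(v')\to\mathrm{Man}^\partial(z)\to\mathrm{Man}(v)$$
maps to the top row of Lemma 2.3. Passing to paths in the last two columns gives the square.

Now fix $(N,f)$, with image $v$. The fibre of $H(M)$ over $(N,f)$ is $\mathcal S(X_f)$, and the fibre of $\mathcal N^h(M)$ over $v$ is $\mathcal N(X_f)$. For $z$ in the latter, take a collar on $M\cup_AN$ and declare the outer copy of $N$ to be free boundary. This is an edge $\beta$ of $\mathrm{Man}^\partial(z)$ from $M\cup_AN$ to $M$, lying over the edge $N$. Its image in $\mathrm{Poin}^\partial(\nu)$ does not depend on $z$.

Composition with $\beta$ takes nullbordisms of $M\cup_AN$ to nullbordisms of $M$ with free boundary $N$. In $\mathrm{Poin}^\partial(\nu)$ it takes $[X_f]$ to the edge $M\times I$. By Theorem A.1(ii), composition with $\kappa^\partial(\beta)$ identifies $LA(X_f)$ with the fibre of $LA^h(M)\to LA(M)$ over $\kappa(N)$. The left square of Lemma 2.3 now gives the assertion. ∎

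### h-cobordisms

Write $\mathcal H(M)=\operatorname{colim}_nH(M\times I^n)$.

**Proposition 3.5.** *The map $\sigma^h$ is a bijection $\pi_0\mathcal N^h(M)\to\mathbb Z$. If $H(M)\to\mathcal H(M)$ is $\varphi$-connected and $\varphi\le d-2$, then $\Phi^h_M$ is $\varphi$-connected.*

**Proof.** Put $\xi=TM\oplus\mathbb R$. Consider the category of $(d+1)$-dimensional cobordisms $W$ with free boundary and a bundle map $TW\to\xi$. The outward normal lifts the free boundary to the sphere bundle $S(\xi)$. So Theorem A.2(ii) applies, with the cofibre of $S(\xi)^{-\xi}\to M^{-\xi}$, which is $\Sigma^\infty M_+$. Let $\Pi(M)\simeq\Omega^\infty\Sigma^\infty M_+$ be the space of paths from $\emptyset$ to $M$ in the realization of this category.

Sending a manifold $Y$ over $M$ to the fibre of $\langle Y\rangle\to T$ is a functor to cospans in $\mathcal C$. It induces a loop map $\tau\colon\Pi(M)\to A(M)$. If $W$ is an edge from $\emptyset$ to $M$, then $M\subset W$ splits $\langle W\rangle\to T$. So $\tau(W)$ is the $K$-theory class of the retractive space $W$, naturally in $W$. Adding a disjoint disc changes its Euler characteristic by one, so $\tau$ is an isomorphism on $\pi_0$.

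The cospan that Theorem A.1(iii) extracts from $\kappa^\partial$ is the one just used. Hence $\sigma^h$ and $\Phi^h_M$ factor as
$$\mathcal N^h(M)\xrightarrow{\iota}\Pi(M)\xrightarrow{\tau}A(M),\qquad H(M)\xrightarrow{\Phi^h_M}\mathcal F^h(M)\to\mathrm{fib}(\tau).$$
Call the second composite $h_M$. It suffices to show that $\iota$ is $(d-1)$-connected and that $h_M$ is $\varphi$-connected.

*The map $\iota$.* The space $\mathcal N^h(M)$ is the space of sections $s$ of $S(\xi)=S^{TM}$ that are standard on $A$. Under Theorem A.2(ii), the object $M$ corresponds to the image of its fundamental class under $(M,A)\to(M,S(\xi))$. A section $s$ factors this map of pairs through $(M,M)$, and $\iota(s)$ is the resulting nullhomotopy.

This nullhomotopy differs from the standard one by the fibrewise suspension of $s$, applied to the fundamental class. Under Atiyah duality, $\iota$ is therefore induced on sections by $S^d\to\Omega^\infty\Sigma^\infty S^d$. That map is $(2d-1)$-connected, so $\iota$ is $(d-1)$-connected. On $\pi_0$ it is the degree of $s$, up to sign.

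*The map $h_M$.* Put $M_n=M\times I^n$. Multiplication by $I^n$ is a functor of cobordism categories which commutes with the functors to cospans. It suspends the collapse maps, so $\Pi(M)\to\Pi(M_n)$ is an equivalence. On $h$-cobordisms it is the stabilization map. By the hypothesis and Theorem A.3(i), it is enough to show that $h_{M_n}$ is $r$-connected for any given $r$ and large $n$.

Take $m$, $n$ and the spaces of partitions $\mathcal P_k$ as in Theorem A.3(ii). A partition is an edge from $\emptyset$ to $M_n$, and adding a handle is composition with a fixed endomorphism of $M_n$. Passing to the colimit over $k$ gives a map $\mathcal P\to\Pi(M_n)_0$ into the base component. It factors through the plus construction, since the target has abelian fundamental group. We obtain a factorization
$$\mathcal P^+\xrightarrow{\ \gamma\ }\Pi(M_n)_0\xrightarrow{\ \tau\ }A(M)_0$$
of Waldhausen's map. It respects the nullhomotopies on $H(M_n)=\mathcal P_0$, as both come from the vanishing of the retractive space.

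For $1\le j\le r+1$ the composite is split injective on $\pi_j$. Hence so is $\gamma$. The source and target of $\pi_j\gamma$ are both isomorphic to the finitely generated group $\pi_j^s(M_+)$. Such a group is not isomorphic to a proper summand of itself, so $\pi_j\gamma$ is an isomorphism. Thus the fibre of Waldhausen's map maps to $\mathrm{fib}(\tau)$ by an $(r+1)$-connected map, and $h_{M_n}$ is $r$-connected. ∎

### Path components

Let $\mathcal N_\infty(X)$ be the usual space of stable normal invariants. Write $L_j=L^h_j(\mathbb Z[\pi_1X],w)$.

**Lemma 3.6.** *The image of $\sigma(v)$ under $LA_0(X)\to L_d$ is the surgery obstruction of the stable normal invariant of $v$.*

**Proof.** Transversality gives a degree one normal map $f\colon N\to X$, with $N$ connected and with a stable isomorphism $TN\cong f^*V$. The only obstruction to destabilizing this isomorphism relative to $A$ lies in
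$$H^d\big(N,A;\pi_d(O/O(d))\big).$$
This group is $\mathbb Z$ for $d$ even and $\mathbb Z/2$ for $d$ odd. By the Poincaré–Hopf theorem, a normal bordism with one handle of index $i$ changes the obstruction by $(-1)^i$ times a fixed generator. So trivial surgeries remove it. Then $N$ is an edge of $\mathrm{Man}(v)$ from $\emptyset$ to $A$, and Proposition 2.4 applies. ∎

**Lemma 3.7.** *Let $M$ be a manifold, and let $v\in\mathcal N(M)$ satisfy $\sigma(v)=0$ in $LA_0(M)$. Then every path in $\mathcal N_\infty(M)$ from the base point to $v$ lifts to $\mathcal N(M)$, up to homotopy relative to its ends.*

**Proof.** The path and $v$ define a point in the fibre of $\mathcal N(M)\to\mathcal N_\infty(M)$. The components of this fibre form the group $H^d(M,A;\pi_d(O/O(d)))$, which is $\mathbb Z$ or $\mathbb Z/2$ as above. It is a quotient of $\pi_0\mathcal N^h(M)=\mathbb Z$. Choose a preimage $s$ of our point.

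By Proposition 3.5, $\sigma^h(s)=\pm s\in K_0(\mathcal C)$. This class maps to $\sigma(v)=0$. By Theorem A.1, $s$ is therefore the Euler characteristic of a difference of quadratic Poincaré objects of dimension $d+1$.

Pass to chains with coefficients in $\mathbb F_2$. If $d+1$ is odd, duality gives $s=0$. If $d+1$ is even, the middle homology carries a nonsingular quadratic form over $\mathbb F_2$, so $s$ is even. In both cases our point lies in the base component of the fibre. ∎

**Proposition 3.8.** *For every $X$ of dimension $d\ge5$, the map $\Phi_X$ is surjective on path components.*

**Proof.** Let $y\in\mathcal F(X)$ lie over $v$. By Lemma 3.6 and Theorem A.4(ii), there is a structure $M\to X$ with the same stable normal invariant as $v$. Replace $X$ by $M$. By Lemma 3.7 we may assume that $v$ is the base point. Then $y$ is given by a class $g\in LA_1(M)$. Consider the homomorphism
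$$\omega\colon LA_1(M)\xrightarrow{\ \partial\ }LA_0(M\times I)\to L_{d+1},$$
where $\partial$ is the connecting map from Theorem A.1(ii).

We first reduce to the case $\omega(g)=0$. Take any normal bordism from $M$ to a structure $(N,f)$. By Lemma 3.7, its path of stable normal invariants lifts to a path $p$ in $\mathcal N(M)$. Using $p$, the point $\Phi_M(N,f)$ is given by a class $g'\in LA_1(M)$.

The base point of $\mathcal N^h(M)$ together with $p$ is a point of the fibre $\mathcal N(X_f)$. By Lemma 3.4, its image under $\sigma$ is $\partial g'$. By Lemma 3.6, $\omega(g')$ is then the surgery obstruction of the bordism, up to a universal sign. Wall realization lets us arrange $\omega(g')=\omega(g)$. Now replace $M$ by $N$. This replaces $g$ by $g-g'$, so we may assume $\omega(g)=0$.

Then $\pm\partial g$ come from $\pi_0LA^h(M\times I)$, by Theorem A.1(iv). By the first assertion of Proposition 3.5 for $M\times I$, they lie in the image of
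$$\sigma\colon\pi_0\mathcal N(M\times I)\to LA_0(M\times I).$$
By Lemma 3.4, the fibre of $\mathcal F^h(M)\to\mathcal F(M)$ over $y$ is the fibre of this $\sigma$ over one of the classes $\pm\partial g$. So $y$ lifts to $\mathcal F^h(M)$. Proposition 3.5 with $\varphi=0$ lifts it further to $H(M)$. The free end of the resulting $h$-cobordism is the required structure. ∎

### The main theorem

**Theorem 3.9.** *Let $(X,A)$ be a connected finite Poincaré pair of formal dimension $d\ge5$, where $A$ is a closed smooth manifold, possibly empty. Let $0\le\varphi\le d-2$. Assume that $H(N)\to\mathcal H(N)$ is $\varphi$-connected for all compact smooth manifolds $N\simeq X$ of dimension at least $d$. Then*
$$\Phi_X\colon\mathcal S(X)\longrightarrow\mathrm{fib}\big(\sigma\colon\mathcal N(X)\to LA(X)\big)$$
*is $\varphi$-connected. The assumption always holds for*
$$\varphi=\varphi(d)=\Big\lfloor\min\Big(\frac{d-1}3,\frac{d-5}2\Big)\Big\rfloor .$$

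**Proof.** The last sentence is Theorem A.3(i). We prove the rest by induction on $\varphi$, for all dimensions at once. The case $\varphi=0$ is Proposition 3.8.

Let $\varphi\ge1$. Every component of $\mathcal F(X)$ contains the image of a manifold. By functoriality it is enough to take $X=M$ a manifold, and to show that the fibre $R(M)$ of $\Phi_M$ over the base point is $(\varphi-1)$-connected.

Let $R^h(M)$ be the corresponding fibre of $\Phi^h_M$. It is $(\varphi-1)$-connected by Proposition 3.5. Lemma 3.4 gives a fibre sequence
$$R(M\times I)\to R^h(M)\to R(M).$$
More generally, the fibre of the second map over any point is a fibre of $\Phi_{X_f}$, where $(N,f)$ is the structure underlying that point. All these fibres are nonempty by Proposition 3.8. So $R(M)$ is connected.

By induction $R(M\times I)$ is $(\varphi-2)$-connected. The long exact sequence shows that $R(M)$ is $(\varphi-1)$-connected. ∎

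## 4. Bundles, Top(d) and TC

For a manifold $M$ and $j<\varphi(d)$, the theorem gives an exact sequence
$$\pi_{j+1}\mathcal N(M)\to LA_{j+1}(M)\to\pi_j\mathcal S(M)\to\pi_j\mathcal N(M)\to LA_j(M).$$
We record three further consequences.

**Corollary 4.1.** *Let $p\colon W\to Z$ be a fibration whose fibres are connected finite Poincaré complexes of dimension $d\ge5$, where $Z$ is a CW complex of dimension at most $\varphi(d)$. Let $V$ be a vector bundle of rank $d$ on $W$, with an equivalence from $S^{-V}$ to the fibrewise Spivak fibration. These data come from a smooth bundle of closed manifolds and its vertical tangent bundle if and only if the section*
$$z\mapsto\sigma(V|W_z)\in LA(W_z)$$
*is homotopic to the zero section.*

**Proof.** By functoriality, $\mathcal S$, $\mathcal N$, $LA$ and $\mathcal F$ can be applied fibrewise to $p$. A smooth bundle structure is a section of the first of these, and it gives a nullhomotopy. Conversely, a nullhomotopy is a lift of $V$ to a section of $\mathcal F$. This lifts to $\mathcal S$ because $\Phi$ is $\varphi(d)$-connected on each fibre. ∎

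**Corollary 4.2.** *For a compact connected smooth manifold $M$ of dimension $d\ge5$, there is a $\varphi(d)$-connected map*
$$\mathrm{fib}\big(\mathcal S(M)\to\mathcal N(M)\big)\longrightarrow\Omega LA(M).$$

**Proof.** Restrict $\Phi_M$ to the fibres over the base point of $\mathcal N(M)$. ∎

So, in this range, the smooth structures with prescribed tangential data form an infinite loop space. It depends only on $S[\Omega M]$ and its duality.

**Corollary 4.3.** *For $d\ge6$ and $1\le j\le\varphi(d)$,*
$$\pi_{d+j}\big(G/\mathrm{Top}(d)\big)\cong LA_j(*,S^{-d}).$$

**Proof.** By the topological Poincaré conjecture and the Alexander trick, $\mathcal S(D^d)$ is the space of smoothings of $D^d$ relative to the boundary. Smoothing theory [KS, Essay V] identifies $\mathcal S(D^d)\to\mathcal N(D^d)$ with
$$\Omega^d\big(\mathrm{Top}(d)/O(d)\big)\to\Omega^d\big(G/O(d)\big).$$
The fibre is $\Omega^{d+1}(G/\mathrm{Top}(d))$. Now apply Corollary 4.2. ∎

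This is the unstable form of the isomorphism $\pi_n(G/\mathrm{Top})\cong L_n(\mathbb Z)$.

**Remark 4.4.** The space $LA(M)$ is accessible to trace methods, as envisaged in [Kr]. Linearization $S[\Omega M]\to\mathbb Z[\pi_1M]$ is an equivalence on quadratic $L$-spectra. By Theorem A.1(i), its fibre on $LA$-theory is $\Omega^\infty(F_{hC_2})$, where $F$ is the relative $K$-theory spectrum with its duality involution. By [DGM], the cyclotomic trace identifies $F$ with the fibre of $TC(S[\Omega M])\to TC(\mathbb Z[\pi_1M])$.

## Appendix. Useful results

**Theorem A.1** ([C2]).

(i) *The space $|\mathrm{Cob}(\nu)|$ is an infinite loop space under direct sum. Its loop space is $\Omega^\infty$ of the pullback of*
$$L(\mathcal C^{op},Q)\xrightarrow{\ \Xi\ }K(\mathcal C)^{tC_2}\longleftarrow K(\mathcal C)^{hC_2},$$
*which is the $LA$-spectrum of Weiss and Williams.*

(ii) *Restriction to the boundary is a bicartesian fibration of cobordism categories, with transport given by gluing. It realizes to a fibre sequence of infinite loop spaces*
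$$|\mathrm{Cob}(\nu')|\to|\mathrm{Cob}^\partial(\nu)|\to|\mathrm{Cob}(\nu)|.$$

(iii) *Sending $P_\partial\to P$ to $P$ is an equivalence from $|\mathrm{Cob}^\partial(\nu)|$ to the realization of the category of cospans in $\mathcal C$. The loop space of the latter is $A(X)$.*

(iv) *The group $LA_0(X,\nu)$ is generated by Poincaré objects, and $\pi_1|\mathrm{Cob}^\partial(\nu)|\to LA_0(X,\nu)\to L_0(\mathcal C^{op},Q)$ is exact.*

Linearization identifies $L_j(\mathcal C^{op},Q)$ with $L^h_{d+j}(\mathbb Z[\pi_1X],w)$. This is the algebraic $\pi$–$\pi$ theorem, see [WW2].

**Theorem A.2.**

(i) ([GMTW]) *Let $V$ be a vector bundle of rank $d$ on $Y$. The collapse map is an equivalence from the realization of the category of $d$-dimensional cobordisms with a bundle map to $V$ to $\Omega^{\infty-1}Y^{-V}$.*

(ii) ([Ge]; see also [LF, §1]) *Let $V$ have rank $d$ on $Y$, let $V'$ have rank $d+1$ on $Y'$, and fix a bundle map $V\oplus\mathbb R\to V'$. Consider $(d+1)$-dimensional cobordisms with a bundle map to $V'$, whose free boundary has a compatible bundle map to $V$. The collapse map is an equivalence from the realization of this category to $\Omega^{\infty-1}$ of the cofibre of $\Sigma^{-1}Y^{-V}\to Y'^{-V'}$.*

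**Theorem A.3.** *Let $M$ be a compact connected smooth manifold of dimension at least $d\ge5$, and put $M_n=M\times I^n$.*

(i) ([Ig], with the $s$-cobordism theorem) *The map $H(M)\to\mathcal H(M)$ is $\varphi(d)$-connected.*

(ii) ([Wa, Theorems 1 and 2 and §5], [WJR, §1.3], with (i)) *Let $\mathcal P_k$ be Waldhausen's space of partitions $W\subset M_n\times I$ obtained from a collar on $M_n\times0$ by attaching $k$ trivial $m$-handles and an $h$-cobordism. Let $\mathcal P$ be the colimit under adding handles. Regarding $W$ as a retractive space gives a map $\mathcal P^+\to A(M)_0$ of connected spaces, which is null on $\mathcal P_0=H(M_n)$. Fix $r$. If $m$ is large and $n$ is large compared with $m$, then:*

- *the map $H(M_n)\to\mathrm{fib}(\mathcal P^+\to A(M)_0)$ is $r$-connected;*
- *for $1\le j\le r+1$, the group $\pi_j\mathcal P^+$ is isomorphic to $\pi_j^s(M_+)$ and maps split injectively to $\pi_jA(M)$.*

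**Theorem A.4.**

(i) ([Ra], [CR]) *The geometric Hopf invariant of the stable Umkehr map of a degree one normal map induces Ranicki's quadratic construction on chains. The cobordism class of the resulting quadratic kernel is Wall's surgery obstruction.*

(ii) ([Wl]) *In dimension $d\ge5$, a degree one normal map with vanishing obstruction in $L_d^h$ is normally bordant, relative to the boundary, to a homotopy equivalence. For a compact connected $d$-manifold $M$, every element of $L^h_{d+1}(\mathbb Z[\pi_1M],w)$ is the obstruction of a normal bordism from $\mathrm{id}_M$ to a homotopy equivalence, relative to $\partial M$.*

## References

[BF] D. Burghelea, Z. Fiedorowicz, *Hermitian algebraic K-theory of simplicial rings and topological spaces*, J. Math. Pures Appl. 64 (1985).

[BL] D. Burghelea, R. Lashof, *Geometric transfer and the homotopy type of the automorphism groups of a manifold*, Trans. Amer. Math. Soc. 269 (1982).

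[BM] M. Bökstedt, I. Madsen, *The cobordism category and Waldhausen's K-theory*, Contemp. Math. 617 (2014).

[C1] B. Calmès, E. Dotto, Y. Harpaz, F. Hebestreit, M. Land, K. Moi, D. Nardin, T. Nikolaus, W. Steimle, *Hermitian K-theory for stable ∞-categories I: Foundations*, Selecta Math. 29 (2023).

[C2] The same authors, *Hermitian K-theory for stable ∞-categories II: Cobordism categories and additivity*, arXiv:2009.07224.

[CR] M. Crabb, A. Ranicki, *The geometric Hopf invariant and surgery theory*, Springer, 2017.

[DGM] B. Dundas, T. Goodwillie, R. McCarthy, *The local structure of algebraic K-theory*, Springer, 2013.

[DWW] W. Dwyer, M. Weiss, B. Williams, *A parametrized index theorem for the algebraic K-theory Euler class*, Acta Math. 190 (2003).

[Ge] J. Genauer, *Cobordism categories of manifolds with corners*, Trans. Amer. Math. Soc. 364 (2012).

[GMTW] S. Galatius, I. Madsen, U. Tillmann, M. Weiss, *The homotopy type of the cobordism category*, Acta Math. 202 (2009).

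[Ha] A. Hatcher, *Concordance spaces, higher simple-homotopy theory, and applications*, Proc. Sympos. Pure Math. 32 (1978).

[HS] W.-C. Hsiang, R. Sharpe, *Parametrized surgery and isotopy*, Pacific J. Math. 67 (1976).

[Ig] K. Igusa, *The stability theorem for smooth pseudoisotopies*, K-Theory 2 (1988).

[Kr] T. A. Kro, *Involutions on S[ΩM]*, thesis, University of Oslo, 2005.

[KS] R. Kirby, L. Siebenmann, *Foundational essays on topological manifolds, smoothings, and triangulations*, Ann. of Math. Stud. 88 (1977).

[LF] J. Lobo Fernandes, *Stable moduli spaces of odd-dimensional manifold triads*, arXiv:2510.17986.

[Ra] A. Ranicki, *The algebraic theory of surgery I, II*, Proc. London Math. Soc. 40 (1980).

[RS] G. Raptis, W. Steimle, *Parametrized cobordism categories and the Dwyer–Weiss–Williams index theorem*, J. Topol. 10 (2017).

[Wa] F. Waldhausen, *Algebraic K-theory of spaces, a manifold approach*, CMS Conf. Proc. 2 (1982).

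[We] M. Weiss, *Surgery and the generalized Kervaire invariant I*, Proc. London Math. Soc. 51 (1985).

[WJR] F. Waldhausen, B. Jahren, J. Rognes, *Spaces of PL manifolds and categories of simple maps*, Ann. of Math. Stud. 186 (2013).

[Wl] C. T. C. Wall, *Surgery on compact manifolds*, 2nd ed., Amer. Math. Soc., 1999.

[WW1] M. Weiss, B. Williams, *Automorphisms of manifolds and algebraic K-theory I*, K-Theory 1 (1988).

[WW2] M. Weiss, B. Williams, *Automorphisms of manifolds and algebraic K-theory II*, J. Pure Appl. Algebra 62 (1989).

[WW3] M. Weiss, B. Williams, *Automorphisms of manifolds*, Surveys on surgery theory 2, Ann. of Math. Stud. 149 (2001).

[WW4] M. Weiss, B. Williams, *Automorphisms of manifolds and algebraic K-theory III*, Mem. Amer. Math. Soc. 231 (2014).
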